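\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[hmargin=2.5cm,vmargin=2.5cm]{geometry}
\usepackage{hyperref}

\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Lie}{Lie}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Severi varieties of K3 surfaces]{Tangential covers and the Kodaira dimension of Severi varieties of K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

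\begin{abstract}
We determine which Severi varieties of a general primitively polarized K3 surface of genus $p$ are uniruled: the variety of curves of geometric genus $g$ is uniruled if and only if $g>2p/3$. Its Kodaira dimension is zero for $g=2p/3$ and positive for $g<2p/3$, and it is of general type for $g\leq p/2$. For $g\leq 3$ the statements about the Kodaira dimension refer to a suitable irreducible component.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper decides when the curves of a given geometric genus in the primitive linear system of a general K3 surface form a uniruled variety. It also shows that in three quarters of the remaining range they form a variety of general type.

Let $(S,L)$ be a general primitively polarized K3 surface with $L^2=2p-2$. The Severi variety $V_g\subset |L|=\PP^p$ is the closure of the locus of integral curves of geometric genus $g$. Its basic structure is understood. It has pure dimension $g$, the general curve in each component is nodal by a theorem of Chen~\cite{Chen19}, and it is irreducible for $g\geq 4$ by a theorem of Bruno and Lelli-Chiesa~\cite{BLC}.

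The next question is its place in the birational classification. When there are at most $p/3$ nodes, one expects to be able to prescribe their positions, and $V_g$ can be studied through linear systems. With more nodes this description breaks down. For $g=1$, Chen, Greer and Yang~\cite{CGY} proved lower bounds on the geometric genus of the curve $V_1$ that tend to infinity with $p$. Barros~\cite{Barros} studied the universal Severi varieties over the moduli space of K3 surfaces of genus $11$. We do not know of an earlier general result on the Kodaira dimension of $V_g$ for $2\leq g<2p/3$. One obstacle is that $V_g$ is very singular, as is its model in the space of stable maps, so a formula for the canonical class does not by itself produce pluricanonical forms.

Our results are summarized in the following table.
\[
\begin{array}{c|c|c|c|c}
\text{range} & 1\leq g\leq p/2 & p/2<g<2p/3 & g=2p/3 & 2p/3<g\leq p\\ \hline
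\kappa(V_g) & g & \geq 2p-3g & 0 & -\infty \text{ (uniruled)}
\end{array}
\]
The last column is elementary, and the content lies in the first three. In the second column we expect $V_g$ to be of general type, but we prove only the stated bound.

The proof needs no information on the singularities of $V_g$. It has two ingredients:
\begin{enumerate}
\item a degeneration of $S$ to an elliptic surface, under which $V_g$ acquires components that are products of symmetric powers of moduli spaces of covers of the fibres;
\item an explicit surface of general type among these moduli spaces, which parametrizes covers of genus $2$ and degree $4$.
\end{enumerate}
It matters that the variety in (2) is a surface. High symmetric powers of a curve are uniruled, whereas all symmetric powers of a surface of general type are of general type. This is why the range we obtain is linear in $p$.

The degeneration in (1) is that of Bryan and Leung~\cite{BL}. The idea of blowing up the elliptic fibres in its total space is due to Chen~\cite{Chen02}, and Zahariuc~\cite{Zah} used a closely related description of limits of stable maps to solve the Severi problem for abelian surfaces. The covers that appear are the tangential covers of Treibich and Verdier~\cite{TV}. We pass from the special to the general fibre by Takayama's semicontinuity theorem~\cite{Tak}.

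\subsection{Organization of the paper}
Section~\ref{sec:tan} collects, with proofs, what we need on tangential covers. The results are stated in Section~\ref{sec:res}. In Section~\ref{sec:deg} we bound the plurigenera of $V_g$ from below by those of families of tangential covers. In Section~\ref{sec:proof} we construct three such families and deduce the main theorem.

\subsection{Conventions and notation}
We work over $\mathbb C$. The plurigenera $P_m$ and the Kodaira dimension $\kappa$ of an irreducible variety are those of a smooth projective model. They do not decrease on passing to a generically finite cover. The word ``general'' refers to a dense Zariski open set.

\section{Tangential covers and their properties}\label{sec:tan}

\subsection{Definition and the Atiyah surface}
Let $(E,0)$ be an elliptic curve.

\begin{definition}[\cite{TV}]
A \emph{tangential cover} of type $(d,h)$ is a morphism $f\colon (C,x)\to(E,0)$ of degree $d$, with $C$ a smooth connected projective curve of genus $h$, such that every holomorphic form on $C$ with trace zero on $E$ vanishes at $x$.
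\end{definition}

Every isogeny is tangential. For $h=2$, the point $x$ is one of the two zeros of the trace-free form.

Let $0\to\cO_E\to N\to\cO_E\to 0$ be a non-split extension, with class $\eta\in H^1(\cO_E)$. Let $X\to E$ be the bundle of lines in $N$. Denote by $D\subset X$ the section given by the subbundle, and by $P\subset X$ the fibre over $0$. Then
\[
\cO_X(D)|_D\cong\cO_D,\qquad K_X=-2D,
\]
and $X\setminus D$ is the $\mathbb G_a$-torsor over $E$ with class $\eta$. For any cover $f\colon C\to E$ we have $f^*\eta\neq0$, as one sees by taking the trace. Hence $X\setminus D$ contains no complete curve.

\subsection{Basic properties}

\begin{lemma}\label{lem:atiyah}
Let $d\geq1$.
\begin{enumerate}
\item We have $h^0(X,dD+P)=d+1$, and the restriction map to the one-dimensional space $H^0(D,\cO_D(0))$ is surjective. The members of $|dD+P|$ have arithmetic genus $d$. Each has the form $jD+A$ with $j\geq0$ and $A\neq D$ integral.
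\item A cover $f\colon(C,x)\to(E,0)$ of degree $d$ is tangential if and only if it lifts to a map $\nu\colon C\to X$ with $\nu^*D=x$. The lift is unique up to the action of $\mathbb G_a$, and it is birational onto a member of $|dD+P|$. Every integral member arises in this way.
\item The integral members of $|dD+P|$ of geometric genus $h$ form a family of dimension at most $h$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $h^0(P)=1$ and $h^1(P)=0$. The first two assertions follow by induction from the sequences
\[
0\to\cO_X((d-1)D+P)\to\cO_X(dD+P)\to\cO_D(0)\to0 .
\]
The genus is given by adjunction. Finally, $(dD+P)\cdot D=1$, while every integral curve other than $D$ meets $D$ positively.

(2) Such a lift is a rational section of the pulled-back torsor whose only singularity is a simple pole at $x$. As $f^*\eta\neq0$, it exists exactly when $f^*\eta$ maps to zero in $H^1(\cO_C(x))$. By Serre duality this means that $f^*\eta$ annihilates the hyperplane $H^0(\omega_C(-x))\subset H^0(\omega_C)$. The annihilator of $f^*\eta$ is the hyperplane of trace-free forms, which proves the criterion. Two lifts differ by an element of $H^0(\cO_C(x))=\mathbb C$.

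Since $\deg\nu^*D=1$, the map $\nu$ is birational onto its image. The class of the image is $dD$ plus a class pulled back from $E$, and restriction to $D$ identifies the latter with $P$. Conversely, the normalization of an integral member of $|dD+P|$ is such a lift.

(3) At a general member $\nu\colon C\to X$ of a family of integral curves of constant geometric genus, the tangent space to the family injects into $H^0(C,\omega_C\otimes\nu^*\omega_X^{-1})$, see~\cite{DH,DS}. Here this space is $H^0(\omega_C(2x))$. All curves of the system pass through $\nu(x)$, which is a smooth point of $\nu(C)$. So the image lies in $H^0(\omega_C(x))$, which has dimension $h$.
\end{proof}

\section{The Kodaira dimension of Severi varieties}\label{sec:res}

\subsection{Basic notation}
Fix $p\geq3$ and $1\leq g\leq p$, and put $\delta=p-g$. Let $(S,L)$ be a general K3 surface with a primitive ample line bundle of degree $2p-2$, and let $V_g=V_g(S,L)$ be as in the introduction.

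On any K3 surface, every component of $V_g$ has dimension $g$, see~\cite{DS}. For general $(S,L)$, the general curve in each component has $\delta$ nodes and no other singularities~\cite{Chen19}. So on each component $V$ there is a rational map
\begin{equation}\label{eq:nodes}
V\dashrightarrow\Sym^\delta S,\qquad C\longmapsto\operatorname{Sing}C .
\end{equation}

\subsection{Statement of the results}

\begin{theorem}[Main Theorem]\label{thm:main}\leavevmode
\begin{enumerate}
\item If $3g>2p$, then every component of $V_g$ is uniruled.
\item If $3g\leq2p$, then $V_g$ has a component $V$ with
\[
\kappa(V)\geq\min(g,\,2p-3g).
\]
In particular $V$ is not uniruled, and it is of general type if $2g\leq p$.
\item For $V$ as in \textup{(2)}, the map~\eqref{eq:nodes} is birational onto its image. If $3g=2p$, then $V$ is birational to $\Sym^\delta S$ and $\kappa(V)=0$.
\end{enumerate}
\end{theorem}

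\begin{remark}
For $g\geq4$ we have $V=V_g$ by~\cite{BLC}. The proof of Theorem~\ref{thm:main} does not use this.
\end{remark}

\begin{corollary}
If $p\geq63$ and $2g\leq p$, then the moduli space of triples $(S,L,C)$ with $C\in V_g(S,L)$ has a component of general type that dominates the moduli space of pairs $(S,L)$.
\end{corollary}

\begin{proof}
The moduli space of pairs is of general type for $p\geq63$ by~\cite{GHS}, and hence so are its generically finite covers. Take the Stein factorization of the component given by Theorem~\ref{thm:main}(2). A fibre space whose base and general fibre are of general type is of general type~\cite{Vie}.
\end{proof}

\section{Degeneration to an elliptic surface}\label{sec:deg}

\subsection{A bound from the degeneration}
Fix an elliptic K3 surface $S_0\to\PP^1$ with a section $\Gamma$ and $24$ nodal fibres. Let $F$ be the fibre class. We take $F_t\cap\Gamma$ as the origin of each smooth fibre $F_t$.

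Let $\cT_{d,h}$ be the set of isomorphism classes of tangential covers of type $(d,h)$ of the smooth fibres. It is a constructible subset of the coarse moduli space of one-pointed stable maps to $S_0$. By Lemma~\ref{lem:atiyah}(2) and (3), the covers of a fixed fibre depend on at most $h-1$ parameters, so $\dim\cT_{d,h}\leq h$.

\begin{definition}
A \emph{block} of type $(d,h)$ is an irreducible component of $\cT_{d,h}$ of dimension~$h$.
\end{definition}

\begin{theorem}\label{thm:deg}
Let $T_1,\dots,T_r$ be distinct blocks, with $T_j$ of type $(d_j,h_j)$. Let $k_j\geq0$ be integers with $\sum k_jd_j=p$ and $\sum k_jh_j=g$, and put
\[
W=\Sym^{k_1}T_1\times\dots\times\Sym^{k_r}T_r .
\]
Then for general $(S,L)$ there is a component $V$ of $V_g$ with $P_m(V)\geq P_m(W)$ for all $m\geq1$. In particular $\kappa(V)\geq\kappa(W)$.
\end{theorem}

We prove this in the next three subsections.

\subsection{The family and its blow-up}\label{sec:family}
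Over a dense open subset $U$ of the irreducible moduli space of pairs $(S,L)$, the components of $V_g$ admit simultaneous resolutions after an \'etale base change. By the invariance of plurigenera~\cite{Siu}, it suffices to prove Theorem~\ref{thm:deg} for the general member of one family that meets $U$.

The class $L_0=\Gamma+pF$ is primitive and ample, and $L_0^2=2p-2$. The deformations of $(S_0,L_0)$ are unobstructed. Their tangent space is the hyperplane of all $\xi\in H^1(T_{S_0})$ with $\xi\cup c_1(L_0)=0$ in $H^2(\cO_{S_0})$. As $F$ is not proportional to $L_0$, a general such $\xi$ satisfies
\begin{equation}\label{eq:KS}
\xi\cup c_1(F)\neq0 .
\end{equation}
We can therefore choose a smooth polarized family $(\cS,\cL)\to B$ over a smooth algebraic curve that meets $U$, has fibre $(S_0,L_0)$ over a point $0\in B$, and has Kodaira--Spencer class satisfying~\eqref{eq:KS}.

Let $E\subset S_0$ be a smooth fibre. In the sequence
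\[
0\to N_{E/S_0}\to N_{E/\cS}\to N_{S_0/\cS}|_E\to0
\]
both ends are trivial. A splitting would lift $E$, and hence $\cO(F)$, to first order, contrary to~\eqref{eq:KS}. So blowing up $\cS$ along $E$ produces the surface $X$ of Section~\ref{sec:tan}, glued to $S_0$ along $D\cong E$.

\subsection{Smoothing combs}
Let $f_i\colon(C_i,x_i)\to F_{t_i}$, for $i=1,\dots,k$, be tangential covers of distinct smooth fibres. Let their types be $(n_i,g_i)$, with $\sum n_i=p$ and $\sum g_i=g$. Attach each $C_i$ to $\Gamma$ at $x_i$. This gives a stable map
\begin{equation}\label{eq:comb}
\Gamma\cup C_1\cup\dots\cup C_k\longrightarrow S_0
\end{equation}
of genus $g$ and class $L_0$, which we call a \emph{comb}.

\begin{lemma}\label{lem:comb}
Every comb is a limit of maps $C\to S_b$, with $b\neq0$, where $C$ is smooth and connected of genus $g$ and is mapped birationally onto a member of $|L_b|$.
\end{lemma}

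\begin{proof}
Let $\widetilde\cS$ be the blow-up of $\cS$ along $F_{t_1},\dots,F_{t_k}$. Its central fibre is $S_0\cup X_1\cup\dots\cup X_k$, with double curves $D_i$. The line bundle $\mathcal M=\cL(-\sum n_iX_i)$ satisfies
\[
\mathcal M|_{S_0}=\cO(\Gamma),\qquad \mathcal M|_{X_i}=\cO(n_iD_i+P_i).
\]
By Lemma~\ref{lem:atiyah}(1), its sections on the central fibre form a space of dimension
\[
1+\sum(n_i+1)-k=p+1,
\]
as on the other fibres. So the linear systems of $\mathcal M$ form a $\PP^p$-bundle $\mathcal P\to B$.

Choose lifts of the $f_i$, with images $A_i\subset X_i$. The equations of $\Gamma$ and $A_i$ restrict to nonzero elements of the same one-dimensional space on $D_i$. After rescaling they glue, so $A=\Gamma\cup\bigcup A_i$ is a point of $\mathcal P$. The curve $A$ has two kinds of singular points.

First, it has a node on each $D_i$. There $\widetilde\cS$ has local coordinates $(u,v,w)$ in which the map to $B$ is $uv$, and the equation of $A$ has nonzero derivative in $w$. So every nearby member of $\mathcal P$ is locally a graph over the curve $uv=b$. For $b\neq0$ it is smooth near this point.

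Second, there are the singular points $y$ of the $A_i$. They lie in the smooth locus of $\widetilde\cS\to B$, and their $\delta$-invariants add up to $\sum(n_i-g_i)=\delta$. In the smooth base of the versal deformation of a reduced plane curve singularity, the locus where the total $\delta$-invariant is preserved is closed of codimension $\delta_y$, see~\cite{DH}. Let $\Sigma\subset(\mathcal P,A)$ be the intersection of the preimages of these loci. Then
\[
\dim\Sigma\geq p+1-\delta=g+1 .
\]

A point of $\Sigma$ over $0\in B$ is a curve $\Gamma\cup\bigcup A_i'$, with $A_i'\in|n_iD_i+P_i|$ integral of geometric genus $g_i$. By Lemma~\ref{lem:atiyah}(3), these points form a set of dimension at most $\sum g_i=g$. Hence $\Sigma$ contains an arc through $A$ that is not contracted in $B$.

Over this arc, normalize the total space of the family of curves near the points $y$. Since the $\delta$-invariant is constant there, Teissier's theorem~\cite{Tei} says that this normalizes all fibres near these points. We get a flat proper family of curves mapping to $\cS$, whose central fibre is~\eqref{eq:comb} and whose other fibres are smooth. These are connected of genus $g$, because the central fibre is reduced and connected of arithmetic genus $g$. By construction they map birationally onto their images.
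\end{proof}

\subsection{Proof of Theorem~\ref{thm:deg}}
We use the following result.

\begin{theorem}[Takayama~\cite{Tak}]\label{thm:tak}
Let $\cV\to B$ be a surjective projective morphism with connected fibres from a normal variety to a smooth curve. Let $Z_1,\dots,Z_s$ be the components of one fibre, with their reduced structure. Then $\sum_iP_m(Z_i)\leq P_m(\cV_b)$ for every $m\geq1$ and general $b$.
\end{theorem}

Let $\overline M\to B$ be the coarse moduli space of stable maps of genus $g$ and class $L_b$ to the fibres of $\cS$. It is projective over $B$. Consider the locus of maps to fibres $S_b$, $b\neq0$, that have smooth domain and are birational onto their image. Take the components of its closure that dominate $B$. There are finitely many, and each has dimension $g+1$. By Lemma~\ref{lem:comb}, every comb lies on one of them.

By the dimension count preceding the definition of a block, each block dominates $\PP^1$. So a general point of $W$ is an unordered collection of covers of distinct fibres, and it defines a comb. The comb determines the collection. Thus $W$ is birational to a $g$-dimensional subvariety $W'$ of the central fibre of $\overline M$. Being irreducible, $W'$ lies on a single component $\cV$ as above. By dimension, $W'$ is a component of the fibre $\cV_0$.

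Normalize $\cV$ and take the Stein factorization of its map to $B$. The general fibre of the resulting family is birational to a component $V$ of $V_g(S_b,L_b)$. Some fibre has a component that maps finitely onto $W'$. Theorem~\ref{thm:tak} now gives $P_m(V)\geq P_m(W)$ for all $m$. \qed

\section{Proof of the main theorem}\label{sec:proof}

We construct blocks of types $(n,1)$, $(3,2)$ and $(4,2)$, and then assemble them by means of Theorem~\ref{thm:deg}.

\subsection{Blocks of genus one}
For $n\geq2$, let $Y_n$ be the smooth projective model of the curve of pairs $(t,G)$, with $G\subset F_t$ cyclic of order $n$. The monodromy group of an elliptic K3 surface with $24$ nodal fibres is $\mathrm{SL}_2(\ZZ)$, see~\cite[Chapter II]{FM}. So $Y_n$ is irreducible. Sending $(t,G)$ to the dual isogeny $F_t/G\to F_t$ identifies $Y_n$ birationally with a block of type $(n,1)$.

For a prime $\ell$, the map $Y_\ell\to\PP^1$ has degree $\ell+1$. It has one ramification point, of index $\ell$, over each nodal fibre, and no others. By the Riemann--Hurwitz formula,
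\begin{equation}\label{eq:genus}
g(Y_\ell)=11\ell-12 .
\end{equation}
Since $Y_n$ covers $Y_\ell$ for $\ell\mid n$, every $Y_n$ has genus at least $10$. The curve $Y_2$ is trigonal of genus $10$, so it is not hyperelliptic.

\subsection{A block of type $(3,2)$}

\begin{lemma}\label{lem:32}
There is a block $T_{3}$ of type $(3,2)$ with $\kappa(T_3)\geq0$.
\end{lemma}

\begin{proof}
Let $E$ be a smooth fibre. By Lemma~\ref{lem:atiyah}, a tangential cover of type $(3,2)$ gives a curve in $X$ with exactly one singular point. The image of this point in $E$ does not depend on the lift. This defines a map $\cT_{3,2}\to S_0$. It suffices to show that the map is dominant, for then some block is generically finite over $S_0$.

There are finitely many isogenies onto $E$ of degree at most $3$. So, by Lemma~\ref{lem:atiyah}(2), the singular points of the integral curves of geometric genus one in $|dD+P|$, $d\leq3$, lie over a finite subset of $E$. Choose $y\in X\setminus D$ over a point outside this subset.

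As $\dim|3D+P|=3$, some member $jD+A$ is singular at $y$. The integral curve $A$ is then singular, so it dominates $E$. Its geometric genus is at least $2$ by the choice of $y$, and is less than its arithmetic genus $3-j$. Hence $j=0$ and $A$ has geometric genus $2$. So the image of $y$ in $E$ lies in the image of $\cT_{3,2}$.
\end{proof}

\subsection{A block of general type}
We recognize general type by the following criterion.

\begin{lemma}\label{lem:double}
Let $T$ be a double cover of a rational surface $Z$. Suppose that the branch divisor has two distinct components $R$ and $R'$, where the normalization of $R$ is non-hyperelliptic of genus at least $3$ and that of $R'$ has positive genus. Then $T$ is of general type.
\end{lemma}

\begin{proof}
After a canonical resolution, we may assume that $Z$ is smooth and projective and that $\varphi\colon T\to Z$ is finite with smooth branch divisor $\Delta\geq R+R'$. Then
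\[
2K_T=\varphi^*(2K_Z+\Delta)\geq\varphi^*(K_Z+R)+\varphi^*(K_Z+R').
\]
Since $h^0(K_Z)=h^1(K_Z)=0$, adjunction gives isomorphisms
\[
H^0(K_Z+R)\cong H^0(K_R),\qquad H^0(K_Z+R')\cong H^0(K_{R'}).
\]
So $K_Z+R'$ is effective, and the map defined by $|K_Z+R|$ restricts to the canonical embedding of $R$. The image of this map is unirational and contains a non-rational curve, so it is a surface. Thus $K_Z+R$ is big, and so is $K_T$.
\end{proof}

\begin{theorem}\label{thm:42}
There is a block $T_4$ of type $(4,2)$ that is a surface of general type.
\end{theorem}

\begin{proof}
\emph{The surface $Z$.} Let $E$ be an elliptic curve. Consider principally polarized abelian surfaces $(J,\theta)$ together with an embedding $E\hookrightarrow J$ such that $\theta\cdot E=4$. If $E'\subset J$ is the complementary elliptic curve, then $J$ is the quotient of $E\times E'$ by the graph of an anti-isometry $\psi\colon E[4]\to E'[4]$ for the Weil pairings. Every pair $(E',\psi)$ arises in this way, see~\cite{FK}. So these objects have as a fine moduli space the modular curve $Y(4)$, which is connected of genus zero.

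As $E$ runs through the smooth fibres of $S_0$, these curves form a smooth surface $Z$, fibred over an open subset of $\PP^1$. By Tsen's theorem $Z$ is rational.

\emph{The double cover.} In genus $2$, the Torelli map identifies the stack of curves of compact type with the stack of principally polarized abelian surfaces. So $Z$ carries a family of stable curves $C$ with $\Pic^0C=J$. Let $\omega$ span the line in $H^0(\omega_C)=(\Lie J)^\vee$ that annihilates $\Lie E$.

If $C$ is singular, then $C=E_1\cup E_2$ and $J=E_1\times E_2$. Since $\theta\cdot E\neq1$, the curve $E$ maps onto both factors, so $\omega$ is nonzero on both components. Hence the zeros of $\omega$ form a finite flat cover $T_4\to Z$ of degree two.

Let $(C,x)$ be a point of $T_4$ with $C$ smooth. Compose the Abel--Jacobi map based at $x$ with the map $J\to E$ dual to the embedding. This is a cover $f\colon(C,x)\to(E,0)$ of degree $4$ for which $f^*$ is the given embedding. Its trace-free form is $\omega$, so $f$ is tangential. The cover $f$ determines both the point of $Z$ and $x$. So a dense open subset of $T_4$ injects into $\cT_{4,2}$.

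\emph{The branching.} We claim that $T_4\to Z$ is simply branched, in the fibre direction, at every point where $J=E_1\times E_2$ as a polarized surface.

Keep $E$ fixed, and let $s$ be a local coordinate on $Y(4)$ at such a point. The Kodaira--Spencer class of this family in $\Sym^2\Lie J$ is a nonzero multiple of $e^2$, where $e$ spans $\Lie E'$. Let $e_i$ span $\Lie E_i$. The locus of products has tangent space $\langle e_1^2,e_2^2\rangle$. Both coordinates of $e$ are nonzero, because $\theta\cdot E'=4$. So the family is transverse to the locus of products, and near the node the family of curves has the equation $uv=s$.

As $\omega$ is a nonzero holomorphic form on each $E_i$, near the node it reads
\[
\omega=(\alpha u+\beta v+\text{higher order terms})\,\frac{du}{u},\qquad\alpha\beta\neq0 .
\]
Its zero locus is a smooth curve on which $s=uv$ vanishes to order exactly two. This proves the claim.

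Now consider the embeddings
\[
E\hookrightarrow E/G_1\times E/G_2,\qquad E\hookrightarrow E\times E/G,
\]
where $G_1\neq G_2$ have order $2$ and $G$ has order $3$. Their degrees are $2+2=4$ and $1+3=4$. So they define curves $R$ and $R'$ in $Z$, which lie in the branch divisor by the claim. The decomposition of a principally polarized surface as a product is unique. Hence $R\neq R'$, and a point of $R$ or $R'$ determines $\{G_1,G_2\}$ or $G$ respectively. The pair $\{G_1,G_2\}$ is equivalent to the third subgroup of order $2$. So $R$ is birational to $Y_2$ and $R'$ to $Y_3$.

Being simply branched, the cover $T_4$ is irreducible, and so it is birational to a block. By~\eqref{eq:genus} and Lemma~\ref{lem:double}, it is of general type.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
We use two facts on symmetric powers. For a surface $T$ we have $\kappa(\Sym^kT)=k\,\kappa(T)$, see~\cite{AA}. The symmetric square of a curve of genus at least $3$ is of general type.

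We first prove (2). Suppose that $2g\leq p$, and put $n=p-2g+2\geq2$. Define
\[
W(p,g)=
\begin{cases}
\Sym^{(g-1)/2}T_4\times Y_n & \text{if $g$ is odd},\\
\Sym^{(g-2)/2}T_4\times Y_2\times Y_n & \text{if $g$ is even and $n>2$},\\
\Sym^{(g-2)/2}T_4\times\Sym^2Y_2 & \text{if $g$ is even and $n=2$}.
\end{cases}
\]
In each case the total degree is $p$, the total genus is $g$, and $W(p,g)$ is of general type. Theorem~\ref{thm:deg} gives a component $V$ with $\kappa(V)=g$.

Suppose next that $2g>p$ and $3g\leq2p$. Put $a=2g-p$ and $c=2p-3g$, so that $3a+2c=p$ and $2a+c=g$. Let
\[
W=\Sym^aT_3\times W(2c,c),
\]
where $W(0,0)$ is a point. By Lemma~\ref{lem:32} we have $\kappa(W)\geq c$. Theorem~\ref{thm:deg} gives a component $V$ with $\kappa(V)\geq2p-3g$. This proves (2).

For (1) and (3), let $V$ be any component of $V_g$ and let $C\in V$ be general. The members of $|L|$ that are singular at the $\delta$ nodes of $C$ form a linear space $\Lambda_C$, with
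\[
\dim\Lambda_C\geq p-3\delta=3g-2p .
\]
The members of $\Lambda_C$ near $C$ are integral, and their only singularities are these $\delta$ nodes. As $C$ lies on no other component of $V_g$, we have $\Lambda_C\subset V$. So $\Lambda_C$ is the closure of the fibre of~\eqref{eq:nodes} through $C$.

If $3g>2p$, then $\dim\Lambda_C>0$ and $V$ is uniruled. This proves (1). If $V$ is as in (2), it is not uniruled, so $\Lambda_C$ is a point and~\eqref{eq:nodes} is birational onto its image. When $3g=2p$ we have $\dim V=2\delta$. Then $V$ is birational to $\Sym^\delta S$, whose Kodaira dimension is zero. This proves (3). \qed

\end{document}
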